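\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hm}{\mathcal H}
\newcommand{\ve}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Unimodular multipliers and convolution powers]{Hessian minors, unimodular Fourier multipliers and the growth of convolution powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\phi$ be a real polynomial on $\R^d$. Up to a logarithm, and uniformly in the coefficients, we compute the local $L^p$ multiplier norm of $e^{i\phi}$ from the minors of the Hessian of $\phi$. This gives the critical loss of derivatives in $L^p$ for every polynomial dispersion relation, and the growth exponent of convolution powers on $\Z^d$ with monomial dissipation and arbitrary analytic phase. We also extend Thom\'ee's characterization of maximum norm stability to every dimension.
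\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the main results}
This paper determines the size of $e^{i\phi}$ as a Fourier multiplier when the curvature of $\phi$ is allowed to degenerate in any way. For $I,J\subset\{1,\dots,d\}$ with $|I|=|J|$, let $\phi_{I,J}$ be the minor of the Hessian $D^2\phi$ with rows $I$ and columns $J$. The empty minor is $1$. Put
\[
 \Hm(\phi)=\max_{I,J}\,\max_{|\xi|\le1}|\phi_{I,J}(\xi)|,\qquad e_p=\Big|\frac1p-\frac12\Big|.
\]
We write $\|\cdot\|_{M_p}$ for the multiplier norm on $L^p(\R^d)$, and we fix $\chi\in C_c^\infty(\R^d)$ equal to $1$ on the unit ball.

\begin{thm}\label{main}
Let $\phi$ be a real polynomial of degree at most $m$ on $\R^d$, and let $1\le p\le\infty$. Then
\[
 C^{-1}\Hm(\phi)^{e_p}\le\|\chi e^{i\phi}\|_{M_p}\le C\,\Hm(\phi)^{e_p}\log^C(2+\Hm(\phi)),
\]
where $C$ depends only on $d$, $m$ and $\chi$.
\end{thm}

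By rescaling we find how many derivatives the equation $\partial_tu=i\phi(D)u$ loses in $L^p$.

\begin{cor}\label{disp}
For a real polynomial $\phi$, let
\[
 \sigma=\max\{2|I|+\deg\phi_{I,J}:\ \phi_{I,J}\not\equiv0\}.
\]
Let $t\neq0$ and $1\le p\le\infty$. Then $(1-\Delta)^{-s/2}e^{it\phi(D)}$ is bounded on $L^p(\R^d)$ if $s>\sigma e_p$, and unbounded if $s<\sigma e_p$.
\end{cor}

It is classical that $s>dme_p$ suffices for a polynomial of degree $m$, and that this threshold is correct for nondegenerate symbols such as $|\xi|^m$; see \cite{Sj,Br,Mi,Hi}. Lower bounds in terms of the rank of the Hessian go back to \cite{He2,Br}. For homogeneous phases, upper bounds in terms of the rank are proved in \cite{SSS} under a smooth factorization condition. We know of no earlier formula that covers all polynomials. The degree and the rank do not suffice: for $\phi=(\xi_1+\xi_2^2)^3$ we have $\det D^2\phi=36\phi$, so $\sigma=10$. The principal part alone gives $6$, and the classical bound gives $12$.

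The harder half of Theorem \ref{main} is the upper bound. Integration by parts confines the kernel to a neighborhood of the range of $\nabla\phi$, but the width of that neighborhood is governed by the largest eigenvalue of $D^2\phi$. This is too wide when the range is thin and curved. Instead we deform the domain of integration into $\C^d$ along a gradient flow, as in the method of steepest descent \cite{Ph}. We do not control the volume of the deformed contour. Only its homology class matters, however, and uniform finiteness in semialgebraic families provides a representative of bounded volume. Tame geometry was used for uniform estimates of oscillatory integrals, in a different way, in \cite{BGZZ}.

\subsection{An application to convolution powers}
Let $a:\Z^d\to\C$ decay exponentially, so that its symbol $F(\xi)=\sum_xa(x)e^{ix\cdot\xi}$ is real analytic. This includes the scalar one-step difference schemes with constant coefficients, both explicit and implicit. Let $Tf=a*f$. The norm of $T^n$ on $\ell^1$ or $\ell^\infty$ is $\|a^{*n}\|_1$.

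Suppose that $|F|\le1$, and let $\Omega$ be the subset of the torus where $|F|=1$. Near a point $\xi_0\in\Omega$ we write
\begin{equation}\label{Q}
 F(\xi_0+\xi)=F(\xi_0)\exp\big(i\alpha\cdot\xi-Q(\xi)\big),\qquad \alpha\in\R^d,\quad Q(\xi)=O(|\xi|^2),\quad \Re Q\ge0.
\end{equation}
We say that $F$ has \emph{monomial dissipation} at $\xi_0$ if, in some linear coordinates and for some finite set $\mathcal A$ of multi-indices,
\[
 \Re Q(\xi)\approx\sum_{\beta\in\mathcal A}|\xi^\beta|\qquad\text{near }0.
\]
The set $\mathcal A$ may be empty. No condition is placed on $\Im Q$. In these coordinates define
\begin{equation}\label{kappa}
 \kappa(\xi_0)=\max\big\{|I|-w\cdot(\mathbf 1_I+\mathbf 1_J+\gamma)\big\}.
\end{equation}
Here $\mathbf 1_I$ is the indicator vector of $I$. The maximum is over all $I,J$ with $|I|=|J|$, all exponents $\gamma$ that occur in the Taylor series of $(\Im Q)_{I,J}$, and all $w\in[0,\infty)^d$ with $w\cdot\beta\ge1$ for $\beta\in\mathcal A$. Only the finitely many coordinatewise minimal $\gamma$ matter. Hence $\kappa(\xi_0)$ is a rational number in $[0,d]$, given by finitely many linear programs.

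\begin{thm}\label{growth}
Suppose that $\max|F|=1$ and that $F$ has monomial dissipation at every point of $\Omega$. Then $\kappa=\max_\Omega\kappa(\xi_0)$ exists, and for $1\le p\le\infty$,
\[
 \lim_{n\to\infty}\frac{\log\|T^n\|_{\ell^p\to\ell^p}}{\log n}=\kappa e_p.
\]
If $\Omega$ is finite, then $n^{\kappa e_p}\lesssim\|T^n\|_{\ell^p\to\ell^p}\lesssim n^{\kappa e_p}\log^Cn$ for $n\ge2$.
\end{thm}

For $d=1$ the dissipation is always monomial, and we recover the known exponent; see \cite{He1,BTW}. For example, the Lax--Wendroff scheme has $\Re Q\approx\xi^4$ and a cubic phase, so $\kappa=1/4$. If $|F|\equiv1$, then $\kappa$ is the maximal rank of the Hessian of $\arg F$.

The equality $\kappa=0$ does not decide whether the powers are bounded. For $d=1$ that question was answered by Thom\'ee \cite{Th} in 1965. The next theorem answers it for all $d$, with no hypothesis on the dissipation.

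\begin{thm}\label{stable}
For every real analytic symbol $F$, the following are equivalent.
\begin{enumerate}
\item $\sup_n\|a^{*n}\|_1<\infty$.
\item $\liminf_n\|a^{*n}\|_1<\infty$.
\item $|F|\le1$, and for each $\xi_0\in\Omega$ there are linear coordinates, an integer $0\le k\le d$ and positive integers $m_1,\dots,m_k$ such that
\[
 \Re Q(\xi)\approx|Q(\xi)|\approx\xi_1^{2m_1}+\dots+\xi_k^{2m_k}\qquad\text{near }0.
\]
\end{enumerate}
\end{thm}

Sufficient conditions in several variables were given by Schreiber \cite{Sc} and by Randles and Saloff-Coste \cite{RS}. The points of positive homogeneous type in \cite{RS} are those that satisfy (3) with $k=d$. The new part of Theorem \ref{stable} is the necessity. In particular, the condition of \cite{RS} is necessary when $\Omega$ is finite.

Throughout, $X\lesssim Y$ stands for $X\le CY$, and $X\approx Y$ for $X\lesssim Y\lesssim X$. In the proof of Theorem \ref{main} the constants depend only on $d,m,\chi$. In statements about $T^n$ they may depend on $F$, but not on $n$.

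\section{Preliminaries}

Let $B$ be the algebra of functions $u(\xi)=\int e^{ix\cdot\xi}\,d\mu(x)$, where $\mu$ is a finite measure on $\R^d$, with norm $\|u\|_B=\|\mu\|$. We use the following standard facts; see \cite{BTW}.

The norms of $B$ and $M_p$ are unchanged by modulations and by invertible affine changes of variable. We have $M_p=M_{p'}$ and
\begin{equation}\label{RT}
 \|u\|_\infty\le\|u\|_{M_p}\le\|u\|_B^{2e_p}\|u\|_\infty^{1-2e_p}.
\end{equation}
Functions in $B$ are uniformly continuous. A locally uniform limit of a bounded sequence in $B$ belongs to $B$. If $u$ is supported in a fixed ball, then $\|u\|_B\lesssim\|u\|_{C^d}$, and the Fourier coefficients of its periodization have $\ell^1$ norm $O(\|u\|_B)$. Finally, if we regard $F$ as a function on $\R^d$, then $\|F^n\|_B=\|a^{*n}\|_1$, and Fubini's theorem gives $\|F^n\|_{M_p}\le\|T^n\|_{\ell^p\to\ell^p}$.

\subsection{Semialgebraic families}
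A family of sets or maps indexed by $t\in\R^N$ is \emph{semialgebraic} if its total space, or its total graph, is semialgebraic.

\begin{prop}\label{tame}
Let $X'_t\subset X_t\subset\R^l$ be semialgebraic families.
\begin{enumerate}
\item Suppose that these sets are compact. The parameter set has a finite semialgebraic partition with the following property. For each part there are a finite simplicial pair $(K,K')$ and a semialgebraic family of homeomorphisms $h_t:(|K|,|K'|)\to(X_t,X'_t)$.
\item If $\dim X_t\le d$, then the $d$-dimensional measure of $X_t$ in any ball of radius $R$ is at most $CR^d$, with $C$ independent of $t$.
\item One can choose a point of each nonempty $X_t$ that depends semialgebraically on $t$.
\end{enumerate}
\end{prop}

Part (1) combines triangulation with Hardt's triviality theorem \cite[Theorems 9.2.1 and 9.3.2]{BCR}. Part (2) follows from the Cauchy--Crofton formula \cite[Chapter 5]{YC}. Part (3) is definable choice \cite[Chapter 6]{vdD}. We also use Stokes' formula for smooth forms on the image of a simplicial chain under a continuous semialgebraic map \cite[Section 3]{HLTV}.

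\subsection{Exponentials of polynomials in $B$}
The two lemmas of this subsection are needed only for Theorem \ref{stable}. The first uses Wiener's device of averaging a Fourier transform.

\begin{lemma}\label{average}
Let $H$ be a complex polynomial with $e^{-H}\in B$. Let $\gamma:\R\to\R^d$ be a polynomial curve such that $\gamma(0)=0$ and $H\circ\gamma$ is constant. Then $H$ is invariant under translation by the linear span $V$ of $\gamma(\R)$.
\end{lemma}

\begin{proof}
Let $\mu$ be the measure that represents $e^{-H}$. If $q$ is a nonconstant polynomial whose real part is bounded below, then $S^{-1}\int_0^Se^{-q(s)}ds\to0$ as $S\to\infty$. Indeed, either $\Re q\to+\infty$, or $\Re q$ is constant and van der Corput's lemma applies. Taking $q=-ix\cdot\gamma$ and using dominated convergence, we get
\[
 U(\xi):=\lim_{S\to\infty}\frac1S\int_0^Se^{-H(\xi+\gamma(s))}\,ds=\int_{V^\perp}e^{ix\cdot\xi}\,d\mu(x).
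\]
Thus $U$ is continuous and $V$-invariant. Taking $q=H(\xi+\gamma)$ instead, we see that $U(\xi)$ is either $0$ or $e^{-H(\xi)}$. Since $U(0)\ne0$, we have $U=e^{-H}$ near $0$. For $v\in V$, the polynomial $\partial_vH$ therefore vanishes near $0$, and hence everywhere.
\end{proof}

\begin{lemma}\label{cylinder}
Let $H$ be a complex polynomial with no constant or linear terms, homogeneous with respect to positive rational weights. Suppose that $\Re H\ge0$ and $e^{-H}\in B$. Then $Z=\{\xi\in\R^d:\Re H(\xi)=0\}$ is a linear subspace, and $H$ is invariant under translation by $Z$.
\end{lemma}

\begin{proof}
Let $b_1,\dots,b_d$ be positive integers proportional to the weights, and let $v\in Z$. Then $\Re H$ vanishes on the curve $(s^{b_1}v_1,\dots,s^{b_d}v_d)$. Since $|e^{-H}|^2\in B$, Lemma \ref{average} shows that $\Re H$ is invariant under $\R v$. It follows that $Z$ is a subspace.

The function $s\mapsto e^{-H(sv)}$ is unimodular and uniformly continuous. Hence the polynomial $H(sv)$ has degree at most one, and so it is zero. Now apply Lemma \ref{average} to $H$ and $\gamma(s)=sv$.
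\end{proof}

\section{Proofs of the main theorems}

We begin with the upper bound in Theorem \ref{main}. The following nonstationary phase estimate needs no upper bound on any derivative of the phase.

\begin{prop}\label{contour}
Let $D$ be the closed unit ball of $\R^d$, and let $W$ be the closed ball of radius $2$ in $\C^d$. Let $\Psi$ be a complex polynomial of degree at most $m$, and let $L>0$. Suppose that
\[
 \Im\Psi\ge0\ \text{ on }D,\qquad \Im\Psi\ge L\ \text{ on }\partial D,\qquad |\nabla\Psi|\ge L\ \text{ on }W.
\]
Then $\big|\int_De^{i\Psi(\xi)}\,d\xi\big|\le C(d,m)e^{-L}$.
\end{prop}

\begin{proof}
Let $A=\{\zeta\in W:\Im\Psi(\zeta)\ge L\}$. By the Cauchy--Riemann equations, the real gradient of $\Im\Psi$ has length $|\nabla\Psi|$. Follow this gradient at unit speed for unit time, starting from $D$. The trajectories stay in $W$, and $\Im\Psi$ increases along them at a rate of at least $L$. Thus $\partial D$ remains in $A$ throughout, and all of $D$ ends in $A$. The inclusion $\partial D\to A$ is therefore null-homotopic.

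The pairs $(A,\partial D)$ form a semialgebraic family, indexed by the data $(\Psi,L)$ that satisfy the hypotheses. Fix one part of the partition in Proposition \ref{tame}(1). By the previous paragraph, the fundamental cycle of the sphere $K'$ is the boundary of a simplicial $d$-chain $c$ in $K$. (For $d=1$ this cycle is the difference of two points.) We fix $c$ once for the whole part. Its image $c_t$ under $h_t$ is supported in $A$ and has boundary $\pm\partial D$. The multiplicities of $c_t$ do not depend on $t$, so its mass is at most $C(d,m)$ by Proposition \ref{tame}(2).

The form $\omega=e^{i\Psi}d\zeta_1\wedge\dots\wedge d\zeta_d$ is exact on $\C^d$. Stokes' formula gives $\int_D\omega=\pm\int_{c_t}\omega$, and $|e^{i\Psi}|\le e^{-L}$ on $A$.
\end{proof}

For $R\ge1$ let
\[
 Y_R=\{x\in\R^d:\ |x-\nabla\phi(\zeta)|\le5R\text{ for some }\zeta\in\C^d\text{ with }|\zeta|\le2R\}.
\]

\begin{lemma}\label{volume}
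We have $|Y_R|\lesssim R^{md+d}\,\Hm(\phi)$.
\end{lemma}

\begin{proof}
By Proposition \ref{tame}(3), for $x\in Y_R$ we can choose $\tau(x)=(\zeta,\eta)\in\C^{2d}$, semialgebraically in $(\phi,R,x)$, such that
\[
 x=\nabla\phi(\zeta)+\eta,\qquad|\zeta|\le2R,\qquad|\eta|\le5R.
\]
The map $\tau$ is injective, and it is $C^1$ on an open subset of full measure in $Y_R$. By Proposition \ref{tame}(2), its image has $d$-dimensional measure $O(R^d)$. Moreover,
\[
 dx_1\wedge\dots\wedge dx_d=\tau^*\Big(\bigwedge_{j=1}^d\big(d(\partial_j\phi)+d\eta_j\big)\Big).
\]
Up to sign, the coefficients of the form in parentheses are the minors $\phi_{I,J}(\zeta)$. These are polynomials of degree at most $md$, so they are $O(R^{md}\Hm(\phi))$ for $|\zeta|\le2R$. The area formula gives the claim.
\end{proof}

\begin{prop}\label{upper}
We have $\|\chi e^{i\phi}\|_B\lesssim\Hm(\phi)^{1/2}\log^C(2+\Hm(\phi))$.
\end{prop}

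\begin{proof}
Since $\chi e^{|\xi|^2}\in B$, it suffices to bound the $L^1$ norm of
\[
 G(x)=\int_{\R^d}e^{i\phi(\xi)-ix\cdot\xi-|\xi|^2}\,d\xi.
\]
Let $x\notin Y_R$, and put $\Psi(z)=\phi(Rz)-Rx\cdot z+iR^2\sum_jz_j^2$. For complex $|z|\le2$,
\[
 |\nabla\Psi(z)|\ge R\big(|\nabla\phi(Rz)-x|-4R\big)\ge R^2.
\]
For real $z$ we have $\Im\Psi(z)=R^2|z|^2$. Proposition \ref{contour} with $L=R^2$ gives
\[
 |G(x)|\lesssim R^de^{-R^2}+\int_{|\xi|>R}e^{-|\xi|^2}d\xi\lesssim e^{-R^2/2}.
\]
The sets $Y_R$ increase to $\R^d$, and $\|G\|_2\lesssim1$ by Plancherel's theorem. Therefore
\[
 \|G\|_1\lesssim|Y_R|^{1/2}+\sum_{j\ge0}|Y_{R+j+1}|\,e^{-(R+j)^2/2}.
\]
Take $R=1+\sqrt{2\log\Hm(\phi)}$ and apply Lemma \ref{volume}.
\end{proof}

For the lower bound we need a stationary phase estimate in which the eigenvalues of the Hessian may have unrelated sizes.

\begin{lemma}\label{stationary}
Given $r\ge1$, $\rho>0$ and $A\ge1$, there are $\rho',C>0$ with the following property. Let $\phi$ be holomorphic on $\{\zeta\in\C^r:|\zeta|<\rho\}$ and real at real points, and let $\Delta_1,\dots,\Delta_r>0$. Suppose that, throughout this ball, every $j\times j$ minor of $D^2\phi$ has modulus at most $A\Delta_j$, and the leading one has modulus at least $\Delta_j$. Then
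\[
 \Big|\int_{\R^r}e^{i\phi}\psi\,d\xi\Big|\le C\Delta_r^{-1/2}\|\psi\|_{C^r}
\]
for all smooth $\psi$ supported in $\{|\xi|<\rho'\}$.
\end{lemma}

\begin{proof}
We use induction on $r$. All constants depend only on $r,\rho,A$. Put $\lambda=\Delta_1$. Since $\Delta_r\lesssim\lambda^r$, we may assume that $\lambda\ge1$. The function $g=\partial_1\phi/\lambda$ satisfies $|\partial_1g|\ge1$. By Cauchy's estimates, its derivatives of each positive order are bounded on $\{|\zeta|\le\rho/2\}$.

Fix a small $\eta>0$, and then take $\rho'$ much smaller. If $|g(0)|\ge\eta$, then $|g|\ge\eta/2$ on the support of $\psi$. Integrating by parts $r$ times in $\xi_1$ gives the bound $C\lambda^{-r}\|\psi\|_{C^r}$, which suffices.

Suppose that $|g(0)|<\eta$, and write $\xi=(\xi_1,\xi')$. By the implicit function theorem, $g=0$ has a small holomorphic solution $\xi_1=h(\xi')$ on a complex ball of fixed radius. This solution is real for real $\xi'$. Put $\phi_1(\xi')=\phi(h(\xi'),\xi')$. Taylor's formula gives
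\[
 \phi-\phi_1=\pm\lambda(\xi_1-h(\xi'))^2E(\xi),
\]
where $E\approx1$ at real points and $E$ has bounded derivatives. In the variable $y=(\xi_1-h)\sqrt E$,
\[
 \int e^{i\phi}\psi\,d\xi_1=e^{i\phi_1(\xi')}\int e^{\pm i\lambda y^2}\widetilde\psi(y,\xi')\,dy=:\lambda^{-1/2}e^{i\phi_1(\xi')}\psi_1(\xi').
\]
Derivatives of $\psi_1$ fall only on $\widetilde\psi$, so van der Corput's lemma gives $\|\psi_1\|_{C^{r-1}}\lesssim\|\psi\|_{C^r}$. This settles the case $r=1$.

For $r>1$, the Hessian of $\phi_1$ is the Schur complement of $\partial_1^2\phi$ in $D^2\phi$, evaluated on the graph of $h$. Hence
\[
 (\phi_1)_{I,J}=\phi_{\{1\}\cup I,\{1\}\cup J}\big/\partial_1^2\phi.
\]
Thus $\phi_1$ satisfies the hypotheses with $A^2$ in place of $A$ and $\Delta_{j+1}/(A\lambda)$ in place of $\Delta_j$. By induction, the integral is $O\big(\lambda^{-1/2}(\Delta_r/\lambda)^{-1/2}\|\psi\|_{C^r}\big)$.
\end{proof}

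\begin{proof}[Proof of Theorem \ref{main}]
The upper bound follows from Proposition \ref{upper} and \eqref{RT}.

For the lower bound, let $\mu_j$ be the largest modulus of a $j\times j$ minor of $D^2\phi$ on the unit ball, and choose $r$ with $\mu_r=\Hm(\phi)$. If $r=0$, the bound follows from \eqref{RT}. Otherwise $\mu_1,\dots,\mu_r$ are positive. For $O\in SO(d)$, let $D_j(O,\xi)$ be the leading $j\times j$ minor of $O^TD^2\phi(\xi)O$. By diagonalizing the Hessian, and by the equivalence of norms on polynomials, the maximum of $|D_j|$ on $SO(d)\times\{|\xi|\le1/2\}$ is comparable to $\mu_j$.

The functions $D_j/\mu_j$ thus lie in a compact set of nonzero elements of a fixed finite-dimensional space of analytic functions on the connected manifold $SO(d)\times\R^d$. A product of nonzero analytic functions is nonzero. By compactness, there is a single point $(O,\xi_*)$, with $|\xi_*|\le1/2$, at which $|D_j|\gtrsim\mu_j$ for all $j\le r$. These bounds persist on a complex ball of fixed radius about $\xi_*$. On that ball every $j\times j$ minor is $O(\mu_j)$.

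Rotate the coordinates by $O$, and let $\psi$ be a fixed bump function of sufficiently small support, translated to $\xi_*$. Apply Lemma \ref{stationary} to $\phi(\xi)-x\cdot\xi$ in the first $r$ variables, and integrate trivially in the others. For $v=\psi e^{i\phi}$ we obtain $\|\widehat v\|_\infty\lesssim\Hm(\phi)^{-1/2}$. Since $v=\psi\cdot\chi e^{i\phi}$, we have for $1\le p\le2$
\[
 1\lesssim\|\widehat v\|_2^2\le\|\widehat v\|_p^p\,\|\widehat v\|_\infty^{2-p}\lesssim\|\chi e^{i\phi}\|_{M_p}^p\,\Hm(\phi)^{-(2-p)/2}.
\]
This is the required bound. The case $p>2$ follows by duality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{disp}]
Here the constants may depend on $t$ and $\phi$. For $R\ge1$ we have $\Hm(t\phi(R\,\cdot))\approx R^\sigma$. By Theorem \ref{main},
\[
 R^{\sigma e_p}\lesssim\|\chi(\cdot/R)e^{it\phi}\|_{M_p}\lesssim R^{\sigma e_p}\log^C(2+R).
\]
Summation over dyadic annuli gives boundedness for $s>\sigma e_p$. Conversely, boundedness forces $s\ge0$ by \eqref{RT}, and it persists when $s$ increases. For $s>0$ we have $\|\chi(\xi/R)(1+|\xi|^2)^{s/2}\|_B\lesssim R^s$. Boundedness therefore gives $R^{\sigma e_p}\lesssim R^s$, so $s\ge\sigma e_p$.
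\end{proof}

We turn to convolution powers.

\begin{proof}[Proof of Theorem \ref{growth}]
Fix $\xi_0\in\Omega$, put $\kappa_0=\kappa(\xi_0)$, and use the coordinates of \eqref{kappa}. We may assume that $n$ is large.

\emph{Lower bound.} Take $I,J,\gamma,w$ as in \eqref{kappa}, with all $w_j>0$. Put
\[
 Q_n(\xi)=nQ(n^{-w_1}\xi_1,\dots,n^{-w_d}\xi_d).
\]
Let $P_n$ be the Taylor polynomial of $Q_n$ of a fixed degree $m\ge\max(|\gamma|+2,\max_j1/w_j)$. On each fixed ball, $Q_n-P_n$ is bounded in $C^d$. The constraints on $w$ show that $\Re Q_n$ is bounded there, so $\Re P_n$ has bounded coefficients. Thus $\chi e^{Q_n-i\Im P_n}$ is bounded in $B$, and by \eqref{Q},
\[
 \|\chi e^{-i\Im P_n}\|_{M_p}\lesssim\|T^n\|_{\ell^p\to\ell^p}.
\]
The coefficient of $\xi^\gamma$ in $(\Im P_n)_{I,J}$ is a fixed nonzero multiple of $n^{|I|-w\cdot(\mathbf 1_I+\mathbf 1_J+\gamma)}$. This bounds $\Hm(\Im P_n)$ from below. Choose a maximizer in \eqref{kappa}, and increase the zero entries of $w$ slightly. Theorem \ref{main} then gives
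\begin{equation}\label{low}
 \|T^n\|_{\ell^p\to\ell^p}\gtrsim_\ve n^{\kappa_0e_p-\ve}.
\end{equation}
If $\xi_0$ is isolated in $\Omega$, then $\mathcal A$ contains the exponent of a pure power of each variable. In that case no entry of $w$ is zero, and \eqref{low} holds with $\ve=0$.

\emph{Upper bound.} Let $\theta$ be a smooth cutoff supported close to $0$. We claim that
\begin{equation}\label{up}
 \|\theta e^{-nQ}\|_B\lesssim_\ve n^{\kappa_0/2+d\ve}\log^Cn.
\end{equation}
Split $\theta$ smoothly into $O(\log^dn)$ pieces, indexed by vectors $\mathbf r=(r_1,\dots,r_d)$ of small dyadic numbers $r_j\gtrsim1/n$. On the piece indexed by $\mathbf r$ we have $|\xi_j|\approx r_j$, except at the smallest scale, where $|\xi_j|\lesssim r_j\approx1/n$.

Suppose that $n\mathbf r^\beta>\log^2n$ for some $\beta\in\mathcal A$. Then $\beta$ involves no variable at the smallest scale, so $n\Re Q\gtrsim\log^2n$ on the piece. Direct differentiation shows that its contribution is $O(1/n)$.

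On each remaining piece, $n\Re Q\lesssim\log^2n$ throughout the box $|\xi_j|\lesssim r_j$. Write $r_j=n^{-w_j}$ and $\eta=2\log\log n/\log n$. Then $w/(1-\eta)$ satisfies the constraints in \eqref{kappa}. Each minor $(\Im Q)_{I,J}$ is a combination, with analytic coefficients, of the monomials $\xi^\gamma$ given by its finitely many minimal exponents. Hence, on the box,
\begin{equation}\label{minor}
 n^{|I|}\,\mathbf r^{\mathbf 1_I+\mathbf 1_J}\,|(\Im Q)_{I,J}|\lesssim n^{\kappa_0+d\eta}=n^{\kappa_0}\log^{2d}n.
\end{equation}

Split the piece smoothly into $O(n^{d\ve})$ boxes with sides comparable to $\min(r_j,n^{-\ve})$, and rescale each of them into the unit ball. In the new variables, $nQ$ differs from its Taylor polynomial $P$ of degree $m>1/\ve$ by a function that is bounded in $C^{d+2}$. The coefficients of $\Re P$ are $O(\log^2n)$. A bounded perturbation of a matrix changes its largest minor, the empty one included, by at most a constant factor. So \eqref{minor} gives $\Hm(\Im P)\lesssim n^{\kappa_0}\log^{2d}n$. The rescaled piece has the form $b\,\chi e^{-i\Im P}$, where $b$ is supported in the unit ball and $\|b\|_{C^d}\lesssim\log^Cn$. Proposition \ref{upper} and summation give \eqref{up}.

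If $\xi_0$ is isolated, the remaining pieces already satisfy $r_j\le n^{-\ve_0}$ for a fixed $\ve_0>0$. The second splitting is then unnecessary, and \eqref{up} holds with $\ve=0$.

Finitely many neighborhoods on which \eqref{up} holds cover $\Omega$. Away from them, $F^n$ decays exponentially in $C^d$. Sum over a partition of unity and interpolate with $\|T^n\|_{\ell^2\to\ell^2}=1$. This gives the upper bounds in the theorem, with $\kappa$ replaced by the maximum of $\kappa(\xi_0)$ over the centers of the cover. Since \eqref{low} holds at every point of $\Omega$, this maximum is $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
Write $\xi=(\xi',\xi'')\in\R^k\times\R^{d-k}$. It is clear that (1) implies (2).

\emph{(3) implies (1).} Give $\xi_j$ the weight $w_j=1/(2m_j)$ for $j\le k$, and put $\rho(\xi')=\sum_{j\le k}\xi_j^{2m_j}$. Since $|Q|\lesssim\rho$, every monomial of $Q$ has weight at least $1$ in $\xi'$. Thus there is a finite expansion
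\begin{equation}\label{expand}
 Q(\xi)=\sum_{\beta}(\xi')^\beta Q_\beta(\xi),\qquad \sum_{j\le k}w_j\beta_j\ge1,
\end{equation}
with $Q_\beta$ analytic. Replace $\xi_j$ by $n^{-w_j}\xi_j$ for $j\le k$. The derivatives of $nQ$ then have polynomial bounds independent of $n$, and $n\Re Q\gtrsim\rho$. Hence, for a cutoff $\theta$ near $0$, the rescaled functions $\theta e^{-nQ}$ are bounded in the Schwartz class, and so in $B$. A partition of unity gives (1).

\emph{(2) implies (3).} We have $|F|\le1$ because $|F|^n\le\|a^{*n}\|_1$. Fix $\xi_0\in\Omega$. Consider linear coordinates, an integer $k$, and rational numbers $w_1\ge\dots\ge w_k\ge w>0$. Give $\xi_j$ the weight $w_j$ for $j\le k$, and the weight $w$ for $j>k$. Call these data \emph{adapted} if both of the following hold:
\begin{itemize}
\item every monomial of $Q$ has weight at least $1$;
\item the sum $H$ of the terms of weight $1$ depends only on $\xi'$, and $\Re H(\xi')>0$ for $\xi'\ne0$.
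\end{itemize}
The choice $k=0$, $w=1$ is adapted.

Suppose that we have adapted data, and that some monomial $(\xi')^\beta(\xi'')^\gamma$ of $Q$ has $\sum_jw_j\beta_j<1$. We show that $k$ can be increased. Such a monomial has $\gamma\ne0$, so its total weight exceeds $1$. Let $w_*$ be the maximum of $(1-\sum_jw_j\beta_j)/|\gamma|$ over these monomials. The maximum is attained, it is rational, and $0<w_*<w$.

Give $\xi''$ the weight $w_*$, and let $\delta_t$ denote the corresponding dilations. All monomials still have weight at least $1$. The part $H_*$ of weight $1$ now involves $\xi''$, and $H_*(\xi',0)=H(\xi')$. We have $nQ(\delta_{1/n}\xi)\to H_*(\xi)$ locally uniformly, so $\Re H_*\ge0$. The functions
\[
 F(\xi_0)^{-n}\,e^{-in\alpha\cdot\delta_{1/n}\xi}\,F(\xi_0+\delta_{1/n}\xi)^n
\]
have norm $\|a^{*n}\|_1$ in $B$, and they converge locally uniformly to $e^{-H_*}$. By (2), $e^{-H_*}\in B$.

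By Lemma \ref{cylinder}, $Z=\{\Re H_*=0\}$ is a subspace under which $H_*$ is invariant. Let $v=(v',v'')\in Z$. Then $(0,v'')=\lim_{t\to0}t^{-w_*}\delta_tv$ lies in $Z$. Hence $(v',0)\in Z$, which forces $v'=0$. So $Z\subset\{\xi'=0\}$, and the inclusion is proper because $H_*$ involves $\xi''$. Change the coordinates $\xi''$ linearly so that $Z$ is spanned by the last coordinate vectors. With the new weights, and with $d-\dim Z>k$ in place of $k$, the data are adapted.

After at most $d$ steps we reach adapted data for which every monomial of $Q$ has weight at least $1$ in $\xi'$ alone. Since $\Re H$ is positive on each punctured coordinate axis of $\R^k$, each $1/w_j$ is an even integer $2m_j$. The expansion \eqref{expand} now gives $Q=H(\xi')+o(\rho(\xi'))$ as $\xi\to0$. By homogeneity, $\Re H\approx|H|\approx\rho$. This proves (3).
\end{proof}

We end with two examples in which the behavior differs from that in one dimension.

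\begin{exmp}
Let $d=2$ and $s_j=\sin^2(\xi_j/2)$.

(a) Let $F=1-\frac14(s_1s_2+s_1^3+s_2^3)$. Then $a$ is finitely supported, $\Omega=\{0\}$, and $Q$ is real with $Q\approx\xi_1^2\xi_2^2+\xi_1^6+\xi_2^6$. The function $Q$ vanishes to order $6$ on both axes, and to order $4$ on every other line through $0$. Under condition (3) of Theorem \ref{stable}, the directions of order greater than $4$ would form a subspace. Hence $\|a^{*n}\|_1\to\infty$. On the other hand $\kappa=0$, so $\|a^{*n}\|_1\lesssim\log^Cn$.

(b) Let $F=\exp\big(-i(\sin\xi_1+\sin^2\xi_2)^3-(s_1+s_2)^\nu\big)$, with $\nu$ a positive integer. Then $\Omega=\{0\}$ and $\Re Q\approx|\xi|^{2\nu}$. At $0$, the Hessian of $\Im Q$ vanishes to order $1$ and its determinant vanishes to order $3$. Therefore
\[
 \kappa=\max\Big\{0,\ 1-\frac3{2\nu},\ 2-\frac7{2\nu}\Big\}.
\]
For $\nu\ge3$ this exceeds the value given by the leading term $\xi_1^3$ of the phase.
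\end{exmp}

\begin{rem}
We do not decide whether the logarithm in Theorem \ref{main} can be removed, nor the endpoint $s=\sigma e_p$ in Corollary \ref{disp}. For symbols without monomial dissipation, Theorem \ref{stable} shows that $\|a^{*n}\|_1\to\infty$, but we do not determine the rate.
\end{rem}

\end{document}
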